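# Velocity Tails of Weak Solutions to the Vlasov–Poisson System: All Positive Moments and Energy Conservation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution of the three-dimensional Vlasov–Poisson system that is bounded in $L^1\cap L^\infty$ conserves mass and propagates each velocity moment of order $k>0$. The result holds in the whole space and on the torus, for both signs of the interaction, and assumes no bound on the kinetic energy. It follows that every bounded integrable datum has a global weak solution, and that finite initial kinetic energy alone forces conservation of energy. We also prove conservation of energy for unbounded renormalized solutions of finite energy in $L^p$, for $p>21/13$ in the whole space and $p>15/7$ on the torus.

## 1. Introduction

### 1.1. The Vlasov–Poisson system

Let $\Omega$ be $\mathbb R^3$ or $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. We study nonnegative solutions $f(t,x,v)$, with $x\in\Omega$ and $v\in\mathbb R^3$, of

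$$
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad f|_{t=0}=f_0,\\
&\rho=\int f\,dv,\qquad E=K*\rho,\qquad K=-\gamma\nabla G.
\end{aligned}\tag{1.1}
$$

Here $G$ is the Green function of $-\Delta$ on $\Omega$. On the torus it has mean zero and solves $-\Delta G=\delta_0-1$. The interaction is repulsive for $\gamma=1$ and attractive for $\gamma=-1$. The velocity moments and the energy are

$$
M_k(t)=\iint|v|^kf\,dx\,dv,\qquad
\mathcal E=\mathcal K+\mathcal P,\qquad
\mathcal K=\tfrac12M_2,\qquad \mathcal P=\tfrac\gamma2\|E\|_2^2 .
$$

Weak solutions of finite energy were constructed by Arsenev [2], Horst–Hunze [10] and DiPerna–Lions [7]. Huang, Wu and Xiong [11] recently showed that they need not be unique, even for bounded data with all moments finite. It therefore matters whether a property holds for some solution or for all of them. We consider two such properties.

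The first is propagation of moments. In $\mathbb R^3$ it was obtained for $k>3$ by Lions and Perthame [13] and for $k>2$ by Pallard [15]. On the torus the threshold was lowered from $14/3$ in [15] to $3$ by Chen–Chen [4], and then to $2$ by Wang [19]. Wu [21] proved propagation for $k>2$ and both signs for every bounded weak solution with bounded kinetic energy. He works in $\mathbb R^3$ and in bounded domains, and notes that the estimates extend to the torus.

All these results start from the energy bound. Results with infinite kinetic energy, such as those of Castella [3] and Chen–Zhang [5], impose further conditions on the datum, typically spatial moments. Wang [20, Remark 1.6] asked whether, for every $k>0$, one can construct a solution that propagates $M_k$ without such conditions. For general integrable data, Ambrosio, Colombo and Figalli [1] construct generalized solutions, whose field may be generated in part by mass that has escaped to infinite velocity.

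The second property is conservation of energy, which was left open in [13] and [1]. Wang [19, Theorem 1.2] proved it under two hypotheses on the solution: $f$ is bounded, and $M_0+M_2$ is bounded on finite time intervals. He points out that these bounds are assumed rather than deduced from the datum. We show that for bounded solutions the hypothesis on $M_2$ can be dropped. If it is kept, boundedness can be replaced by an $L^p$ bound.

### 1.2. The common flux mechanism

Let $\rho_n$ be the density of the particles with $2^n\le|v|<2^{n+1}$. The mass that crosses this shell during $[0,T]$ is controlled by

$$
\Phi_n=2^{-n}\int_0^T\!\!\iint\frac{\rho_n(t,x)\rho(t,y)}{|x-y|^2}\,dx\,dy\,dt .
$$

The $L^1\cap L^\infty$ bound gives only $\Phi_n\le C2^n$. We improve this by combining two estimates.

The first concerns pairs of particles. With no moment assumption, we show that

$$
\int_0^T\!\!\iint_{|x-y|\le r}\rho(t,x)\rho(t,y)\,dx\,dy\,dt\le Cr .
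$$

The field is thus square integrable up to a logarithm. The proof uses a two-particle multiplier in the spirit of the interaction Morawetz estimate [6]. Multipliers of this kind appear in Gasser–Jabin–Perthame [9] and, for pairs of relativistic particles, in Wang [20]. We localize the multiplier in the relative velocity, which makes it admissible for a solution with no finite moment.

The second is the density estimate of [19], which combines Serre's compensated integrability [17, 18] with a determinant inequality. We apply it to one velocity shell at a time, on the time scale $2^{-n}$. Related localizations were used by Katriadakis [12], with subsets of the support, and by Wu [21], with velocity weights.

Together the two estimates give $\sum_n\Phi_n^2/n<\infty$. Since the harmonic series diverges, $\liminf\Phi_n=0$, so no mass reaches or leaves infinite velocity. Both estimates also improve when the fast particles have small mass. This yields a superlinear recursion for the velocity tail, which covers all $k>0$ at once.

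### 1.3. Main results

A *bounded weak solution* is a nonnegative distributional solution of (1.1) that belongs to $L^\infty(0,T;L^1\cap L^\infty)$ for every $T$. Statements at a fixed time refer to the weakly continuous representative. Unless specified otherwise, $\Omega\in\{\mathbb R^3,\mathbb T^3\}$ and $\gamma\in\{-1,1\}$ are arbitrary. We write $\langle v\rangle=(1+|v|^2)^{1/2}$.

**Theorem 1.1 (Propagation of all positive moments).** *Let $f$ be a bounded weak solution with datum $0\le f_0\in L^1\cap L^\infty$. Then $M_0(t)=M_0(0)$ for all $t\ge0$. If $k>0$ and $M_k(0)<\infty$, then for every $T>0$,*

$$
\sup_{0\le t\le T}M_k(t)+\int_0^T\!\!\iint\langle v\rangle^{k-1}|E|f\,dx\,dv\,dt\le C. \tag{1.2}
$$

*The constant depends only on $T$, $k$, $M_k(0)$ and the norm of $f$ in $L^\infty(0,T;L^1\cap L^\infty)$.*

**Theorem 1.2 (Energy conservation without an a priori energy bound).** *Every bounded weak solution with $M_2(0)<\infty$ satisfies $\mathcal E(t)=\mathcal E(0)$ for all $t\ge0$. Both $\mathcal K$ and $\mathcal P$ are finite and locally absolutely continuous.*

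**Corollary 1.3 (Existence and unconditional uniqueness).** *Every $0\le f_0\in L^1\cap L^\infty$ is the datum of a global bounded weak solution. If $\Omega=\mathbb R^3$ and $f_0$ has compact support, there is only one such solution.*

**Theorem 1.4 (Energy conservation for unbounded solutions).** *Let $p>21/13$ if $\Omega=\mathbb R^3$, and $p>15/7$ if $\Omega=\mathbb T^3$. Let $f$ be a renormalized solution on $[0,T]$ with datum $0\le f_0\in L^1$, and suppose that*

$$
D:=\operatorname*{ess\,sup}_{0<t<T}\iint\bigl(\langle v\rangle^2f+f^p\bigr)\,dx\,dv<\infty. \tag{1.3}
$$

*Then*

$$
\int_0^T\!\!\iint\langle v\rangle|E|f\,dx\,dv\,dt\le C(T,p,D), \tag{1.4}
$$

*$f$ is a distributional solution, and $\mathcal E(t)=\mathcal E(0)$ for all $t\in[0,T]$.*

**Remark 1.5 (Scope of the results).** Theorem 1.1 and Corollary 1.3 answer the question in [20, Remark 1.6], in both geometries and for every solution. For $k\ge2$, the new point is that the kinetic energy is not assumed finite at positive times. The same applies to the uniqueness statement, which is known within the finite-energy class [11].

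In $\mathbb R^3$, the range in Theorem 1.4 contains the Horst–Hunze range $p\ge(12+3\sqrt5)/11$. The exponent $21/13$ cannot be lowered in (1.4); see Remark 5.3. We do not decide whether energy is conserved for smaller $p$, and we do not claim that $15/7$ is optimal.

**Notation and conventions.** On the torus, $|x|$ is the distance to the origin. In both geometries $|G(x)|\le C_0|x|^{-1}$ and $|K(x)|\le C_0|x|^{-2}$. We set $\delta_\Omega=0$ on $\mathbb R^3$ and $\delta_\Omega=1$ on $\mathbb T^3$.

Fix a radial nonincreasing $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. Put $\chi_R=\chi(\cdot/R)$ and $\psi=\chi_2-\chi_{1/2}$, so that

$$
\mathbf 1_{\{1\le|v|<2\}}\le\psi\le\mathbf 1_{\{1/2\le|v|<4\}}.
$$

For a sequence $(a_n)$ we write $\tilde a_n=a_{n-1}+a_n+a_{n+1}$. Space–time norms are taken over $(0,T)\times\Omega$.

Section 2 fixes the solution classes. Section 3 proves the pair and shell estimates, and Section 4 combines them. Section 5 treats the energy and concludes the proofs.

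## 2. Preliminaries

### 2.1. Weak solutions and the Coulomb majorant

For $h\ge0$ on $\Omega$, let $Ih=|\cdot|^{-2}*h$. Set $H=I\rho$, so that $|E|\le C_0H$. Splitting the kernel at radius $r$ gives $Ih\le4\pi r\|h\|_\infty+r^{-2}\|h\|_1$. Optimizing in $r$ and using the symmetry of the kernel, we obtain

$$
\|Ih\|_\infty\le C\|h\|_1^{1/3}\|h\|_\infty^{2/3},\qquad
\int Hh\,dx\le\|\rho\|_1\|Ih\|_\infty. \tag{2.1}
$$

In particular, if $0\le f\le F$ and $\|f(t)\|_1\le M$, then

$$
\iint_{|v-u|\le L}Hf\,dx\,dv\le C_{M,F}L^2\qquad(u\in\mathbb R^3,\ L>0). \tag{2.2}
$$

Thus $Ef$ is locally integrable with no moment assumption.

**Definition 2.1.** Let $0\le f\in L^\infty(0,T;L^1)$ and $E=K*\rho$. We call $f$ a *distributional solution* if $Ef$ is locally integrable and

$$
\int_0^T\!\!\iint f(\partial_t\varphi+v\cdot\nabla_x\varphi+E\cdot\nabla_v\varphi)+\iint f_0\varphi(0)=0
$$

for all $\varphi\in C_c^\infty([0,T)\times\Omega\times\mathbb R^3)$. We call $f$ a *renormalized solution* if this identity holds with $\beta(f),\beta(f_0)$ in place of $f,f_0$, and the same $E$, for every bounded $\beta\in C^1([0,\infty))$.

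A bounded weak solution has a representative that is weak-$*$ continuous in $L^\infty$. It obeys the $L^1$ and $L^\infty$ bounds at every time. For every $t$ and every $\varphi\in C_c^\infty(\Omega\times\mathbb R^3)$, it satisfies

$$
\iint\varphi f(t)=\iint\varphi f_0+\int_0^t\!\!\iint(v\cdot\nabla_x\varphi+E\cdot\nabla_v\varphi)f. \tag{2.3}
$$

By (2.2) and a spatial cutoff, one may also take $\varphi=\varphi(v)\in C_c^\infty(\mathbb R^3)$.

Our estimates use only the size of the force, so we work in a larger class that also contains approximate solutions.

**Definition 2.2.** A *dominated solution* on $[0,T]$ is a measurable pair $(f,E)$ that satisfies (2.3) and

$$
0\le f(t)\le F,\qquad \|f(t)\|_1\le M,\qquad |E(t,x)|\le C_0H(t,x)\qquad(0\le t\le T).
$$

Until the end of Section 4, $f$ is a dominated solution. Constants depend only on $T,M,F$ unless stated otherwise.

### 2.2. Shells and tails

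For integers $n\ge0$ and real $R\ge1$, define

$$
\rho_n=\int_{2^n\le|v|<2^{n+1}}f\,dv,\qquad m_n(t)=\|\rho_n(t)\|_1,\qquad
\Phi_n=2^{-n}\int_0^T\!\!\int H\rho_n\,dx\,dt,
$$

$$
\mu(R)=\sup_{0\le t\le T}\iint_{|v|\ge R}f(t),\qquad
\mu_0(R)=\iint_{|v|\ge R}f_0 .
$$

We also set $\mu(0)=M$. From (2.2), and from (2.3) with $\varphi=\chi_{2^n}(v)$,

$$
\Phi_n\le C2^n,\qquad
\sup_{0\le t\le T}\Bigl|\iint\chi_{2^n}(v)\bigl(f(t)-f_0\bigr)\Bigr|\le C\Phi_n. \tag{2.4}
$$

## 3. The pair and shell estimates

### 3.1. A two-particle inequality

Let $R\in\{0\}\cup[1,\infty)$. Put $\theta=1-\chi_R$ if $R\ge1$, and $\theta=1$ if $R=0$. Primes denote evaluation at $(x',v')$, and we write $z=x-x'$ and $w=v-v'$. Define

$$
\varrho_R=\int\theta f\,dv,\qquad d\pi_t=\theta\theta'ff'\,dx\,dv\,dx'\,dv',
$$

$$
S_R(L)=\int_0^T\sup_{u\in\mathbb R^3}\iint_{|v-u|\le4L,\ |v|\ge R}Hf\,dx\,dv\,dt .
$$

The measure $\pi_t$ has mass at most $\mu(R)^2$.

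**Lemma 3.1 (Pairs with a given relative speed).** *Suppose that $1\le\alpha\le2$ and that $S_R(L)\le\Lambda L^\alpha$ for all $L\ge1$. Then, for $0<r\le1/4$ and $N\ge1$,*

$$
\begin{aligned}
&\int_0^T\pi_t\bigl(|z|\le r,\ N\le|w|<2N\bigr)\,dt\\
&\qquad\le Cr\Bigl[\int_0^T\pi_t\bigl(N/2\le|w|<4N\bigr)\,dt+\frac{\mu(R)^2}{N}+\mu(R)\Lambda N^{\alpha-2}\Bigr].
\end{aligned}\tag{3.1}
$$

*Proof.* Define

$$
Z(z)=\chi(4z)\frac{z}{(r^2+|z|^2)^{1/2}},\qquad
\Psi(z,w)=N^{-2}\psi(w/N)\,Z(z)\cdot w .
$$

Since $Z$ is supported in $\{|z|<1/2\}$, it is smooth on $\Omega$ in both geometries. The Hessian of $(r^2+|z|^2)^{1/2}$ is at least $r^2(r^2+|z|^2)^{-3/2}\mathrm{Id}$. Hence

$$
w\cdot\nabla_z\Psi\ge\frac1{3r}\mathbf 1_{\{|z|\le r,\ N\le|w|<2N\}}-C\,\mathbf 1_{\{N/2\le|w|<4N\}}. \tag{3.2}
$$

Moreover, $|\Psi|\le C/N$ and $|\nabla_w\Psi|\le C/N^2$, and $\Psi$ vanishes for $|w|\ge4N$.

We claim that

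$$
\begin{aligned}
\Bigl[\int\Psi\,d\pi_t\Bigr]_{t=0}^{t=T}
={}&\int_0^T\!\!\int\bigl(w\cdot\nabla_z\Psi+(E-E')\cdot\nabla_w\Psi\bigr)\,d\pi_t\,dt\\
&+\int_0^T\!\!\int\Psi\,\bigl(\theta'E\cdot\nabla\theta+\theta E'\cdot(\nabla\theta)'\bigr)ff'.
\end{aligned}\tag{3.3}
$$

The pairings in (2.3) are absolutely continuous in time. The product rule therefore gives the transport equation for $ff'$ against test functions $\varphi_1(x,v)\varphi_2(x',v')$. By density it holds against all smooth compactly supported functions of $(x,v,x',v')$.

Apply it to $\Psi\theta\theta'\chi_{L_1}(v)\chi_{L_2}(x)$, omitting the last factor on the torus. By (2.2) with $u=v'$,

$$
\int_{|w|\le4N}|E|ff'\le CN^2,
$$

and the same holds with $E'$. Thus every term in (3.3) converges absolutely. The derivatives of the two cutoffs contribute $O(N/L_1)$ and $O(L_1/L_2)$. Letting $L_2\to\infty$ and then $L_1\to\infty$ proves (3.3).

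The left side of (3.3) is at most $C\mu(R)^2/N$ in absolute value. The term containing $\nabla_w\Psi$ is bounded by

$$
CN^{-2}\mu(R)S_R(N)\le C\mu(R)\Lambda N^{\alpha-2}.
$$

The last line of (3.3) is present only for $R\ge1$. For fixed $v'$, the function $\Psi\nabla\theta$ is supported in $\{|v|\ge R\}$ and in a velocity ball of radius $4\min(N,R)$. By symmetry, that line is bounded by

$$
\frac{C\mu(R)}{NR}\,\Lambda\min(N,R)^\alpha\le C\mu(R)\Lambda N^{\alpha-2}.
$$

Inserting (3.2) into (3.3) proves the lemma. ∎

### 3.2. Non-concentration of the density

Let $I_\varepsilon$ denote convolution with $k_\varepsilon(x)=|x|^{-2}\mathbf 1_{\{|x|>\varepsilon\}}$. Then

$$
\|(I-I_\varepsilon)h\|_1\le4\pi\varepsilon\|h\|_1. \tag{3.4}
$$

**Theorem 3.2 (Pair estimate).** *For $R\in\{0\}\cup[1,\infty)$, $r>0$ and $0<\varepsilon\le1/2$,*

$$
\int_0^T\pi_t(|z|\le r)\,dt\le C\mu(R)^{7/5}r, \tag{3.5}
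$$

$$
\|I_\varepsilon\varrho_R\|_{L^2_{t,x}}^2\le C\mu(R)^{7/5}\log(1/\varepsilon). \tag{3.6}
$$

*Proof. Step 1: reductions.* We have $k_\varepsilon*k_\varepsilon\le\|k_\varepsilon\|_2^2\le C/\varepsilon$ and $k_\varepsilon*k_\varepsilon(z)\le C/|z|$. Therefore

$$
\|I_\varepsilon\varrho_R(t)\|_2^2\le C\int\frac{d\pi_t}{\varepsilon+|z|}.
$$

A dyadic decomposition of $\{\varepsilon<|z|\le1\}$ shows that, for each $R$, (3.5) implies (3.6).

Estimate (3.5) is immediate for $r>1/4$. Pairs with small relative velocity satisfy

$$
\pi_t(|z|\le r,\ |w|<1)\le\min\{C\mu(R)r^3,\ \mu(R)^2\}\le C\mu(R)^{5/3}r. \tag{3.7}
$$

It remains to sum (3.1) over $N=1,2,4,\dots$. The first two terms in its bracket have sum at most $C\mu(R)^2$. The third is summable as soon as $\alpha<2$.

*Step 2: the case $R=0$.* By (2.2), Lemma 3.1 applies with $\alpha=2$ and $\Lambda=C$. Summing over dyadic $N\le8L$ and using (3.7), we get

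$$
\int_0^T\pi_t(|z|\le r,\ |w|\le8L)\,dt\le Cr\log(2L)\qquad(r>0,\ L\ge1). \tag{3.8}
$$

We use this to lower $\alpha$. Let $h(x)=\int_{|v-u|\le4L}f(t,x,v)\,dv$. Then $h\le CL^3$, and every ball satisfies

$$
\Bigl(\int_{B(y,r)}h\Bigr)^2\le\pi_t(|z|\le2r,\ |w|\le8L).
$$

Hence, for $0<\varepsilon\le1$,

$$
\|Ih\|_\infty\le CL^3\varepsilon+M+C\sum_{\substack{r=2^i\varepsilon\le2\\ i\ge1}}r^{-2}\,\pi_t(|z|\le2r,\ |w|\le8L)^{1/2}.
$$

The right side does not depend on $u$. By (2.1), (3.8) and Cauchy–Schwarz in time,

$$
S_0(L)\le C\bigl(L^3\varepsilon+\varepsilon^{-3/2}\sqrt{\log(2L)}\bigr).
$$

The choice $\varepsilon=L^{-6/5}$ gives $S_0(L)\le CL^{9/5}\sqrt{\log(2L)}\le CL^{19/10}$. Step 1 now proves (3.5) and (3.6) for $R=0$.

*Step 3: the case $R\ge1$.* Let $\lambda\ge2$ and $\varepsilon=1/\lambda$, and split $H=I_\varepsilon\rho+(I-I_\varepsilon)\rho$. Step 2, (3.4) and Chebyshev's inequality give

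$$
|\{(t,x):H>\lambda\}|\le C\lambda^{-2}\log\lambda .
$$

Consequently $\|H\mathbf 1_{\{H>2\}}\|_{L^{5/3}_{t,x}}\le C$.

Now let $h=\int_{|v-u|\le4L,\ |v|\ge R}f\,dv$. Then $\|h\|_1\le\mu(R)$ and $h\le CL^3$, so $\|h\|_{5/2}\le C\mu(R)^{2/5}L^{9/5}$. Since

$$
\int Hh\le2\|h\|_1+\|H\mathbf 1_{\{H>2\}}\|_{5/3}\|h\|_{5/2},
$$

we obtain $S_R(L)\le C\mu(R)^{2/5}L^{9/5}$. Step 1, with $\alpha=9/5$ and $\Lambda=C\mu(R)^{2/5}$, completes the proof. ∎

### 3.3. Compensated integrability on a velocity shell

We use the following theorem of Serre [17, 18]. If $B\in L^1(\mathbb R^4)$ takes values in the symmetric positive semidefinite $4\times4$ matrices, and its row-wise divergence is integrable, then

$$
\int_{\mathbb R^4}(\det B)^{1/3}\le C\|\operatorname{Div}B\|_{L^1}^{4/3}. \tag{3.9}
$$

We also use Wang's determinant inequality [19, Lemma 3.3]. If $0\le g(v)\le F_g$ has bounded support, then

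$$
\det\int\binom1v\otimes\binom1v\,g\,dv\ge cF_g^{-2}\Bigl(\int g\,dv\Bigr)^6. \tag{3.10}
$$

To recall its proof, let $m=\int g>0$, and let $u$ and $\Sigma$ be the mean and covariance of $g/m$. The determinant equals $m^4\det\Sigma$. By Markov's inequality, half of the mass lies in the ellipsoid $(v-u)\cdot\Sigma^{-1}(v-u)\le6$. Thus $m\le CF_g\sqrt{\det\Sigma}$, which gives (3.10).

**Lemma 3.3 (Shell estimate).** *Let $W\ge1$, and let $E(t,x)$ be any measurable field. Suppose that $0\le g\le F_g$, that $g$ and $q$ vanish for $|v|>4W$, and that*

$$
\partial_tg+v\cdot\nabla_xg+\operatorname{div}_v(Eg)=q
$$

*in distributions on $(0,T)\times\Omega\times\mathbb R^3$. Put $m(t)=\|g(t)\|_1$, and assume that*

$$
\Theta:=\|m\|_{L^\infty(0,T)}+\|q\|_{L^1_{t,x,v}}+W^{-1}\|Eg\|_{L^1_{t,x,v}}<\infty .
$$

*Then $\rho_g=\int g\,dv$ satisfies, with an absolute constant,*

$$
\|\rho_g\|_{L^2_{t,x}}^2\le CF_g^{2/3}\Bigl(W\Theta^{4/3}+\delta_\Omega W^2\int_0^Tm^{4/3}\,dt\Bigr). \tag{3.11}
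$$

*Proof.* Take $\eta\in C_c^\infty(0,WT)$ with $0\le\eta\le1$ and $\int|\eta'|\le2$. With $\xi=(1,v/W)$, set

$$
B(s,x)=\eta(s)\int\xi\otimes\xi\;g(s/W,x,v)\,dv .
$$

This tensor is positive semidefinite, $|B|\le C\eta\rho_g$, and

$$
\operatorname{Div}_{s,x}B=\eta'\int\xi g\,dv+\frac\eta W\int\bigl(\xi q+(0,E/W)g\bigr)\,dv .
$$

Since $ds=W\,dt$, we have $\|\operatorname{Div}B\|_{L^1}\le C\Theta$. By (3.10), $\det B\ge c\eta^4W^{-6}F_g^{-2}\rho_g^6$. Hence

$$
\int_0^T\!\!\int\eta(Wt)^{4/3}\rho_g^2\,dx\,dt\le CF_g^{2/3}W\int_{\mathbb R\times\Omega}(\det B)^{1/3}\,ds\,dx .
$$

In $\mathbb R^3$, we apply (3.9) and let $\eta$ tend to one.

On the torus, extend $B$ periodically in $x$. Fix $0\le\zeta\in C_c^\infty((-1,2)^4)$ equal to one on $[0,1]^4$, and apply (3.9) to $\zeta(s-i,x)B$ for $i\in\mathbb Z$. With Hölder's inequality in $s$, this gives

$$
\int_i^{i+1}\!\!\int_{\mathbb T^3}(\det B)^{1/3}
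\le C\Bigl(\int_{i-1}^{i+2}\!\!\int_{\mathbb T^3}|\operatorname{Div}B|\Bigr)^{4/3}
+C\int_{i-1}^{i+2}\|B(s)\|_1^{4/3}\,ds .
$$

The sum over $i$ is at most $C\Theta^{4/3}+CW\int_0^Tm^{4/3}\,dt$. We conclude as before. ∎

Apply the lemma with $W=2^n$, $n\ge1$, and $g=\psi(v/W)f$. In this case $q=W^{-1}fE\cdot(\nabla\psi)(v/W)$. Therefore $m\le\tilde m_n$ and $\Theta\le C(\mu(2^{n-1})+\tilde\Phi_n)$. We obtain

$$
2^{-n}\|\rho_n\|_{L^2_{t,x}}\le C(b_n+e_n), \tag{3.12}
$$

where

$$
b_n=\Bigl(\int_0^T\tilde m_n^{4/3}\,dt\Bigr)^{1/2},\qquad
e_n=2^{-n/2}\bigl(\mu(2^{n-1})+\tilde\Phi_n\bigr)^{2/3}.
$$

At every time $\sum_{l\ge n}\tilde m_l(t)\le3\mu(2^{n-1})$, so

$$
\sum_{l\ge n}b_l^2\le C\mu(2^{n-1})^{4/3}. \tag{3.13}
$$

## 4. Moment propagation

### 4.1. The flux inequality

**Lemma 4.1 (Flux inequality).** *For $n\ge1$, $R\ge1$ and $A\ge1$,*

$$
\Phi_n\le C2^{-n}R^2\mu(2^n)+C\sqrt{An}\,\mu(R)^{7/10}(b_n+e_n)+C2^{-An}. \tag{4.1}
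$$

*Proof.* Take $\varepsilon=2^{-(A+2)n}$ and write

$$
H=I(\rho-\varrho_R)+I_\varepsilon\varrho_R+(I-I_\varepsilon)\varrho_R .
$$

We integrate each term against $2^{-n}\rho_n$. Since $0\le\rho-\varrho_R\le CR^3$, the first term is bounded pointwise by $CR^2$, by (2.1). For the second we use Cauchy–Schwarz, (3.6) and (3.12). For the third we use (3.4) and $\rho_n\le C2^{3n}$. These give the three terms of (4.1), in order. ∎

### 4.2. Conservation of mass

**Proposition 4.2 (No flux at infinite velocity).** *Every dominated solution conserves mass. Moreover,*

$$
e_n\le C2^{-n/3},\qquad \Phi_n\le C\sqrt n\,(b_n+2^{-n/3})\qquad(n\ge1), \tag{4.2}
$$

$$
\mu(2^{n+1})\le\mu_0(2^n)+C\Phi_n\qquad(n\ge0), \tag{4.3}
$$

$$
\mu(2^l)\le\mu_0(2^n)+C\bigl(\log(l/n)\bigr)^{-1/2}\qquad(1\le n<l). \tag{4.4}
$$

*Proof.* Lemma 4.1 with $R=A=1$ gives

$$
\Phi_n\le C\sqrt n\,(b_n+e_n+2^{-n}).
$$

The bound $\Phi_n\le C2^n$ from (2.4) implies $e_n\le C2^{n/6}$. Since $b_n\le C$, it follows that $\Phi_n\le C2^{n/4}$. Inserting this into the definition of $e_n$ proves (4.2). By (3.13),

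$$
\sum_{n\ge1}\frac{\Phi_n^2}{n}\le C. \tag{4.5}
$$

Thus $\Phi_n\to0$ along a subsequence. Passing to the limit along it in (2.4) shows that $\|f(t)\|_1=\|f_0\|_1$ for every $t$.

We may now replace $\chi_{2^n}$ by $1-\chi_{2^n}$ in (2.4), which gives (4.3). Finally, $\sum_{n\le i<l}1/i\ge\log(l/n)$. By (4.5), some $i\in[n,l)$ therefore satisfies $\Phi_i\le C(\log(l/n))^{-1/2}$. Using (4.3) at this index proves (4.4). ∎

### 4.3. Decay of the tails and completion of the range

**Proposition 4.3 (Moment estimate).** *Let $k>0$ and $M_k(0)<\infty$. Then*

$$
\sup_{0\le t\le T}M_k(t)+\int_0^T\!\!\iint\langle v\rangle^{k-1}Hf\le C(T,M,F,k,M_k(0)).
$$

*Proof.* Constants may now depend on $k$ and $M_k(0)$. Note that $\mu_0(R)\le M_k(0)R^{-k}$.

*Step 1: a recursion for the tail.* Let $\tau(s)=\mu(2^s)$ for real $s\ge0$. This function is nonincreasing. By (4.4) it tends to zero, at a rate that depends only on the allowed constants.

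For $s\ge1000$, the interval $[0.99s+1,\,s-1]$ contains at least $s/200$ integers. By (3.13), one of them satisfies

$$
\sqrt n\,b_n\le C\tau(0.99s)^{2/3}.
$$

For this $n$, use (4.3), and then (4.1) with $R=2^{0.49s}$ and $A=1$. We have $2^{-n}R^2\le2^{-s/100}$, and $e_n\le C2^{-n/3}$ by (4.2). With $c=\min(k,1)/200$, it follows that

$$
\tau(s)\le C_12^{-2cs}+C_1\,\tau(0.49s)^{7/10}\,\tau(0.99s)^{2/3}. \tag{4.6}
$$

*Step 2: some polynomial decay.* Choose the following constants in order:

- $\varepsilon_0\in(0,1)$ with $C_1\varepsilon_0^{11/30}\le1/2$;
- $s_0\ge1000$ with $\tau(s_0)\le\varepsilon_0/2$ and $C_12^{-cs_0}\le\varepsilon_0/2$;
- $\kappa_0\in(0,c]$ with $2^{-3\kappa_0s_0}\ge1/2$.

We claim that

$$
\tau(s)\le\varepsilon_02^{-\kappa_0s}\qquad(s\ge s_0). \tag{4.7}
$$

This holds on $[s_0,3s_0]$ by monotonicity. Suppose that it holds on $[s_0,s_1]$ with $s_1\ge3s_0$, and let $s_1<s\le s_1/0.99$. Both $0.49s$ and $0.99s$ lie in $[s_0,s_1]$. Since

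$$
\tfrac7{10}+\tfrac23=\tfrac{41}{30},\qquad
\tfrac7{10}\cdot0.49+\tfrac23\cdot0.99=1.003>1,
$$

inequality (4.6) gives

$$
\tau(s)\le\tfrac12\varepsilon_02^{-\kappa_0s}+C_1\varepsilon_0^{41/30}2^{-\kappa_0s}\le\varepsilon_02^{-\kappa_0s}.
$$

This proves (4.7) by induction. By (4.2) and (3.13), there is therefore $\kappa>0$ such that

$$
\Phi_n\le C2^{-\kappa n}\qquad(n\ge0). \tag{4.8}
$$

*Step 3: improvement of the exponent.* Suppose that (4.8) holds with $0<\kappa\le k$. By (4.3), $\mu(R)\le CR^{-\kappa}$ for $R\ge1$. Hence $b_n+e_n\le C2^{-2\kappa n/3}$. Lemma 4.1 with $R=2^{0.49n}$ and $A=k+1$ yields

$$
\Phi_n\le C2^{-(\kappa+0.02)n}+C\sqrt n\,2^{-(0.343+2/3)\kappa n}+C2^{-(k+1)n}.
$$

Because $0.343+2/3>1.009$, estimate (4.8) holds with $\kappa+\min(\kappa,1)/200$ in place of $\kappa$. Finitely many repetitions give (4.8) with $\kappa=k$, and one more gives an exponent larger than $k$. Thus

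$$
\sum_{n\ge0}2^{kn}\Phi_n\le C.
$$

Together with (2.2) for $|v|\le1$, this bounds $\int_0^T\!\iint\langle v\rangle^{k-1}Hf$. Finally, (4.3) gives

$$
M_k(t)\le2^kM+\sum_{n\ge0}2^{k(n+2)}\bigl(\mu_0(2^n)+C\Phi_n\bigr).
$$

The right side is bounded, because $\sum_{n\ge0}2^{kn}\mu_0(2^n)\le C_kM_k(0)$. ∎

## 5. Energy conservation

### 5.1. An energy-equality criterion

We return to the field $E=K*\rho$ and write $j=\int vf\,dv$.

**Lemma 5.1 (Integrable power implies energy equality).** *Let $f\ge0$ satisfy (2.3) on $[0,T]$. Suppose that $M_0+M_2$ is bounded, that $\rho(t)\in L^{6/5}$ for every $t$, and that*

$$
\int_0^T\!\!\iint\langle v\rangle Hf<\infty. \tag{5.1}
$$

*Then, for every $t\in[0,T]$,*

$$
\mathcal K(t)-\mathcal K(0)=\int_0^t\!\!\int E\cdot j=\mathcal P(0)-\mathcal P(t).
$$

*Proof.* By (5.1) and a spatial cutoff, we may take $\varphi=\frac12|v|^2\chi_L(v)$ in (2.3). Since $|\nabla_v\varphi|\le C|v|$, dominated convergence as $L\to\infty$ gives the first equality. The test functions $\phi(x)\chi_L(v)$ give in the same way the time-integrated form of $\partial_t\rho+\operatorname{div}j=0$.

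For small $\varepsilon$, let $G_\varepsilon=(1-\chi_\varepsilon)G$, multiplied also by $\chi_{1/\varepsilon}$ if $\Omega=\mathbb R^3$. This kernel is smooth, even and compactly supported. It satisfies $|G_\varepsilon|\le C|x|^{-1}$ and $|\nabla G_\varepsilon|\le C|x|^{-2}$ uniformly in $\varepsilon$. Since $\rho,j\in L^\infty_tL^1_x$, the continuity equation for $\rho(t,x)\rho(t,y)$ gives

$$
\Bigl[\frac12\iint G_\varepsilon(x-y)\rho(x)\rho(y)\,dx\,dy\Bigr]_0^t
=\int_0^t\!\!\iint\nabla G_\varepsilon(x-y)\cdot j(x)\rho(y)\,dx\,dy\,ds .
$$

Let $\varepsilon\to0$. Dominated convergence applies on the left by the Hardy–Littlewood–Sobolev inequality, and on the right by (5.1). The limit is

$$
\bigl[\tfrac12\|E\|_2^2\bigr]_0^t=-\gamma\int_0^t\!\!\int E\cdot j .
$$

Multiplying by $\gamma$ gives the second equality. ∎

### 5.2. Unbounded solutions

For unbounded $f$, we use shells that record the size of $f$ as well as the speed.

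**Proposition 5.2 (Integrability of the power).** *Under the hypotheses of Theorem 1.4, the integral in (5.1) is at most $C(T,p,D)$.*

*Proof.* Constants in this proof depend on $T,p,D$. Put

$$
\sigma=\frac2{p-1},\qquad \nu_0=\frac\sigma3+\frac76+\frac{\delta_\Omega}2 .
$$

In both geometries the hypothesis on $p$ says exactly that $\nu_0<9/4$. In particular $\sigma<13/4$. Since the mass is bounded, we may lower $p$ and assume $2\le\nu_0<9/4$. Define $\varepsilon\in(0,1/6]$ by $2\varepsilon=3-4\nu_0/3$.

*Step 1: the shells.* Let $\omega=\max(1,|v|,f^{1/\sigma})$, so that $\iint\omega^2f\le D$ for almost every $t$. For $n\ge0$ and $W=2^n$, redefine

$$
\rho_n=\int_{W\le\omega<2W}f\,dv,\qquad \Phi_n=W^{-1}\int_0^T\!\!\int H\rho_n,
$$

and set $\Phi_{-1}=0$. Then $\rho=\sum_{n\ge0}\rho_n$, and

$$
\|\rho_n(t)\|_1\le CW^{-2},\qquad \|\rho_n(t)\|_\infty\le CW^{\sigma+3}. \tag{5.2}
$$

By (2.1), $\Phi_n\le CW^{(2\sigma+1)/3}\le CW^{5/2}$. Thus

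$$
\Phi_n\le CW^{a-2}\qquad(n\ge0) \tag{5.3}
$$

holds with $a=9/2$. We show that (5.3) for some $a\in[0,9/2]$ implies (5.3) with $\frac89a-\varepsilon$ in place of $a$.

*Step 2: the density of a shell.* Let $\bar\chi$ be the radial profile of $\chi$, and let $\beta_R(s)=s\,\bar\chi(s^{1/\sigma}/R)$. This function is bounded and $C^1$. Set

$$
g=\chi_{2W}(v)\beta_{2W}(f)-\chi_{W/2}(v)\beta_{W/2}(f),
$$

omitting the second term if $n=0$. Then

$$
f\mathbf 1_{\{W\le\omega<2W\}}\le g\le f\mathbf 1_{\{W/2\le\omega<4W\}}\le(4W)^\sigma .
$$

Since $f$ is renormalized, $g$ solves the equation of Lemma 3.3 with

$$
q=E\cdot\bigl(\beta_{2W}(f)\nabla\chi_{2W}-\beta_{W/2}(f)\nabla\chi_{W/2}\bigr),
$$

again without the second term if $n=0$. We have $|q|\le CW^{-1}Hf\,\mathbf 1_{\{W/2\le\omega<4W\}}$. Hence $\Theta\le C(W^{-2}+\tilde\Phi_n)\le CW^{a-2}$, and (3.11) gives

$$
\|\rho_n\|_{L^2_{t,x}}\le CW^{\nu-2},\qquad \nu:=\nu_0+\tfrac23a\in[2,21/4].
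$$

Interpolation with the first bound in (5.2) yields

$$
\|\rho_n\|_{L^{2/\vartheta}_tL^{2/(2-\vartheta)}_x}\le CW^{\vartheta\nu-2}\qquad(0<\vartheta\le1). \tag{5.4}
$$

*Step 3: the interaction of two shells.* Put $\vartheta_2=(2-\varepsilon)/\nu$ and $\vartheta_1=4/3-\vartheta_2$. Both numbers lie in $[1/3,1]$. Apply (5.4) to $\rho_n$ with $\vartheta_1$ and to $\rho_l$ with $\vartheta_2$. The reciprocals of the spatial exponents add up to $4/3$, and those of the time exponents add up to $2/3$. The Hardy–Littlewood–Sobolev and Hölder inequalities therefore give

$$
\int_0^T\!\!\int\rho_n\,I\rho_l\le C\,2^{(4\nu/3-4+\varepsilon)n}\,2^{-\varepsilon l}.
$$

Summing over $l$ gives (5.3) with $a$ replaced by

$$
\tfrac43\nu-3+\varepsilon=\tfrac89a-\varepsilon .
$$

After finitely many repetitions, (5.3) holds with some $a<0$. The integral in (5.1) is then at most $C\sum_n4^n\Phi_n\le C$. ∎

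### 5.3. Proofs of the main results

*Proof of Theorem 1.1.* A bounded weak solution is a dominated solution on each interval $[0,T]$. Apply Propositions 4.2 and 4.3. ∎

*Proof of Theorem 1.2.* Proposition 4.3 with $k=2$ bounds $M_2$ and gives (5.1). The usual interpolation $\|\rho\|_{5/3}\le CF^{2/5}M_2^{3/5}$ shows that $\rho(t)\in L^{6/5}$ for every $t$. Lemma 5.1 applies. ∎

*Proof of Corollary 1.3.* For small $\varepsilon$, let $K_\varepsilon=(1-\chi_\varepsilon)K$. This kernel is bounded and Lipschitz. The Vlasov equation with field $E^\varepsilon=K_\varepsilon*\rho^\varepsilon$ and datum $f_0\mathbf 1_{\{|x|+|v|\le1/\varepsilon\}}$ therefore has a global solution $f^\varepsilon$, transported by a volume-preserving flow [8]. These are dominated solutions with $M=\|f_0\|_1$ and $F=\|f_0\|_\infty$.

By (2.2) and (2.3), their pairings with a fixed test function are uniformly Lipschitz in time. Along a subsequence, $f^\varepsilon(t)$ thus converges weak-$*$ in $L^\infty$, for every $t$, to some $f(t)$ with the same bounds. By (4.4), the velocity tails are small uniformly in $\varepsilon$ and in $t\le T$. Hence $\rho^\varepsilon(t)\to\rho(t)=\int f(t)\,dv$ against continuous functions that vanish at infinity.

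For fixed small $\eta>0$, it follows that $K_\eta*\rho^\varepsilon\to K_\eta*\rho$ pointwise and boundedly. Moreover,

$$
\|K_\varepsilon-K_\eta\|_1+\|K-K_\eta\|_1\le C\eta\qquad(\varepsilon<\eta).
$$

Thus $E^\varepsilon\to K*\rho$ in $L^1_{\rm loc}([0,\infty)\times\Omega)$. Together with the weak-$*$ convergence of $f^\varepsilon$, this allows passage to the limit in the weak formulation.

Now let $\Omega=\mathbb R^3$, let $f_0$ have compact support, and let $f$ be any bounded weak solution. By Theorem 1.1 all its moments are bounded on $[0,T]$. For the shells of Section 2.2, the bound on $M_7$ and (2.1) give $\|I\rho_n\|_\infty\le C2^{-n/3}$. Hence $E$ is bounded.

For $k\ge2$, (2.3) and Hölder's inequality then give $M_k'\le k\|E\|_\infty M^{1/k}M_k^{1-1/k}$, so that

$$
M_k(t)^{1/k}\le M_k(0)^{1/k}+t\|E\|_\infty M^{1/k}.
$$

Letting $k\to\infty$ shows that the velocity support stays bounded. Therefore $\rho\in L^\infty((0,T)\times\mathbb R^3)$. By Loeper's theorem [14], a given datum has at most one weak solution with bounded density. ∎

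*Proof of Theorem 1.4.* Proposition 5.2 gives (5.1), and hence (1.4). In particular $Ef\in L^1$. Taking $\beta(s)=L\arctan(s/L)$ and letting $L\to\infty$ shows that $f$ is a distributional solution.

It therefore has a representative that is weakly continuous in $L^p$ and satisfies (2.3). By lower semicontinuity, the bound (1.3) holds at every time, and so does (5.2). Interpolation in (5.2) gives $\|\rho_n(t)\|_{6/5}\le C2^{(\sigma-7)n/6}$, which is summable in $n$. Lemma 5.1 completes the proof. ∎

**Remark 5.3 (What is critical at $p=21/13$).** Let $\Omega=\mathbb R^3$, $\gamma=-1$ and $1<p<21/13$. Let $Q$ be a nonzero, bounded, compactly supported steady state, for instance a polytrope [16]. By scaling and Galilean invariance, for any unit vector $e$,

$$
f(t,x,v)=\frac1{s\ell^2}\,Q\Bigl(\frac{x-tVe}{\ell},\frac{v-Ve}{s}\Bigr)
$$

solves (1.1). Up to fixed positive factors,

$$
M_0=s^2\ell,\qquad \iint f^p=s^{3-p}\ell^{3-2p},\qquad \iint|E|f=s^4 .
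$$

Since $p<21/13$, there is $b\in(0,1/4)$ with $3b(p-1)\ge4p-6$. Take $s=V^{-b}$ and $\ell=(sV)^{-2}$, and let $V\to\infty$. The quantity $D$ in (1.3) stays bounded, while

$$
\iint|v||E|f\ge cV^{1-4b}\longrightarrow\infty .
$$

Thus (1.4) fails below $21/13$. These solutions conserve energy, so the example limits the estimate and not the conservation law.
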